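\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pleq}{\preccurlyeq}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\Lhat}{\widehat{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\gap}{\mathrm{gap}}
\newsavebox{\algsave}
\newenvironment{algbox}
 {\par\medskip\noindent\begin{lrbox}{\algsave}\begin{minipage}{0.96\linewidth}}
 {\end{minipage}\end{lrbox}\fbox{\usebox{\algsave}}\par\medskip}

\begin{document}

\title{A Linear-Time Algorithm for Solving\\ Symmetric, Diagonally Dominant Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized algorithm that solves a linear system $Ax=b$, where $A$ is symmetric and weakly diagonally dominant with $m$ nonzero entries, in time
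$O(m\log(1/\epsilon))$.
Its output $\tilde x$ satisfies
$\E\norm{\tilde x-A^{\dagger}b}_A^2\le\epsilon^2\norm{A^{\dagger}b}_A^2$.
The best previous bound, due to Jambulapati and Sidford, is larger by a factor polynomial in $\log\log n$, where $n$ is the dimension.
We place no restriction on the nonzero structure of $A$ or on the magnitudes of its entries.
Like theirs, our bound counts exact operations on real numbers.

The algorithm alternates between a reduction that removes vertices from the graph of $A$ and a reduction that removes edges.
It uses no low-stretch trees, and it never needs a sampled graph to be a spectral sparsifier.
\end{abstract}

\section{Introduction}\label{sec:intro}

We show that linear systems in symmetric, weakly diagonally dominant (SDD) matrices can be solved to constant accuracy in time proportional to the size of the input.
Spielman and Teng~\cite{ST} obtained accuracy $\epsilon$ in time $O(m\log^c n\log(1/\epsilon))$.
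A series of improvements brought the factor $\log^c n$ down to $(\log\log n)^{O(1)}$~\cite{JS}.
In Theorem~\ref{thm:main} we replace it by a constant.

It is enough to treat Laplacian matrices of weighted graphs.
Our solver is recursive, and its next step depends on the density of the graph.
If the average degree is below a large constant, it eliminates most of the vertices.
This multiplies the number of edges by a constant.
If the average degree is above that constant, it makes recursive calls on much sparser random subgraphs.
A potential of the form $n^{1-\alpha}m^{\alpha}$ shrinks geometrically under both steps.

Most of the work lies in the second step.
A subgraph sampled at a constant rate typically has a few directions in which it approximates the Laplacian $L$ badly.
A recursive call only promises an error that is small in the norm of the sample, and that error may lie in exactly those directions.
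Running the call to accuracy $1/\mathrm{polylog}(n)$ is one remedy, but it costs a factor of $\log\log n$.

We instead discard the part of the answer that we cannot trust.
We group the vertices into small clusters and keep only the differences within clusters, which a spanning tree controls.
We then recompute one value per cluster from a fresh and sparser sample, again keep only the local part, and continue with larger clusters.
The samples shrink fast enough that their total size is linear.
Each sample must contain the edges that are important at its level.
We find these edges for all levels together, spending constant expected time per edge on average.

The rest of this section fixes the notation and states the edge reduction.
Section~\ref{sec:prior} describes earlier work, and Section~\ref{sec:background} collects the results that we quote.
Section~\ref{sec:elim} gives the vertex reduction, and Section~\ref{sec:solver} combines the two reductions to prove the main theorem.
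Sections~\ref{sec:clusters} through~\ref{sec:sweep} construct the edge reduction.

\emph{The constants in this paper are enormous, and we have made no effort to reduce them.}
We also do not analyze the algorithm in limited precision, so we make no claim about its bit complexity.

\subsection{Definitions and Notation}

A symmetric matrix $A$ is SDD if $A(i,i)\ge\sum_{j\ne i}|A(i,j)|$ for every $i$.
We assume that it has no zero row.
We write $A^\dagger$ for the pseudo-inverse, $\norm{x}_A$ for $\sqrt{x^TAx}$, and $A\pleq B$ when $B-A$ is positive semidefinite.
Logarithms are base 2.

Graphs have positive edge weights $w_e$ and may have parallel edges.
Loops are deleted whenever a contraction creates them.
For an edge $e=(u,v)$, let
\[
a_e=\sqrt{w_e}\,(\chi_u-\chi_v),
\]
where $\chi_u$ is the unit vector at $u$.
For a graph or set of edges $F$, let $L_F=\sum_{e\in F}a_ea_e^T$ and $\norm{x}_F=\norm{x}_{L_F}$.
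The graph under discussion is $G=(V,E)$.
It is connected, it has $n\ge2$ vertices and $m$ edges, and its Laplacian is $L=L_E$.

We work on a random-access machine with words of $\Theta(\log m)$ bits and with real registers.
Arithmetic operations, square roots and comparisons take unit time, as does drawing a uniform real or a uniform integer from a range.
We also allow the operation, familiar from quadtrees, that returns the place value of the leading binary digit in which two numbers differ.
This operation appears only in Appendix~\ref{sec:list}, in a data structure that affects the running time but not the output.

\subsection{Solvers and Reductions}

\begin{definition}[Solvers]
A random matrix $Z$ is a \emph{$\delta$-solver} for $G$ if, for every fixed vector $x$,
\[
\E\norm{x-ZLx}_L^2\le\delta^2\norm{x}_L^2 .
\]
A \emph{solver} is a $(1/4)$-solver.
\end{definition}

We represent $Z$ by a \emph{linear circuit}.
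This is a list of instructions, each of which forms a fixed linear combination of at most two inputs or earlier results.
Its size counts its inputs, instructions and outputs.
A circuit of size $s$ applies $Z$ to a vector in time $O(s)$.
Run backwards, it applies $Z^T$ in time $O(s)$.

Each of our two reductions builds a solver for $G$ with the help of \emph{calls}.
A call passes a connected graph to a routine that uses fresh randomness and returns a circuit for a solver for that graph.
Each returned circuit is copied once or applied once.
The \emph{overhead} of a reduction is the expected time it spends on everything other than the calls and this use of their results.

The edge reduction is governed by the integers
\begin{equation}\label{eqn:h}
h_0=\lfloor (m/n)^{1/10}\rfloor,\qquad h_{j+1}=\lfloor h_j^{1.1}\rfloor .
\end{equation}
Whenever they appear, $h_0$ exceeds a sufficiently large absolute constant.
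In particular,
\begin{equation}\label{eqn:growth}
h_{j+1}\ge h_j^{1.05}\ge 2h_j,\qquad j\le\log h_j,\qquad \prod_{l\le j}h_l\le h_j^{21}.
\end{equation}
For fixed $\gamma,c>0$, it follows that $\sum_{i\ge j}h_i^{-\gamma}\log^c h_i=O(h_j^{-\gamma}\log^c h_j)$.

\begin{theorem}[Edge Reduction]\label{thm:edges}
There are absolute constants $\beta_0$ and $C_1$ for which the following holds.
If $h_0\ge\beta_0$, then \texttt{ReduceEdges} builds a solver for $G$ with overhead at most $C_1m$.
Its calls fall into levels $j=0,1,\dots$.
At level $j$ it makes at most $C_1\log^2h_j$ calls, each on a graph with at most $n$ vertices and at most $m/h_j^{1/4}$ edges.
\end{theorem}

\section{Related Work}\label{sec:prior}

We discuss only algorithms with proved asymptotic running times.

\subsection{General Graphs}

Spielman and Teng~\cite{ST} obtained the first nearly-linear time solver by applying subgraph preconditioners, which go back to Vaidya, recursively.
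Up to powers of $\log\log n$, Koutis, Miller and Peng~\cite{KMP} reduced the time to $m\log n\log(1/\epsilon)$, and Cohen, Kyng, Miller, Pachocki, Peng, Rao and Xu~\cite{CKM} reduced it to $m\log^{1/2}n\log(1/\epsilon)$.

The closest result to ours, and the best of which we know, is that of Jambulapati and Sidford~\cite{JS}.
They replace low-stretch trees by ultrasparse subgraphs and obtain expected time
\[
O\big(m(\log\log n)^{c}\log(1/\epsilon)\big).
\]
In the arXiv version of their paper, $c$ may be any constant above $6+2\sqrt{10}$.
Their theorem is stated for polynomially bounded weights, and it bounds the mean-square error, as ours does.

\subsection{Linear Time in Special Cases}

Linear time was known for planar graphs~\cite{KM}, and for graphs whose average degree is at least a sufficiently large power of $\log n$ (see~\cite{KLP} and the discussion in~\cite{JS}).
Kyng, Lee, Peng, Sachdeva and Spielman~\cite{KLPSS} construct approximate factorizations of linear size.
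These can be applied in linear time, but constructing them costs additional logarithmic factors.

\subsection{Techniques That We Use}

Analyzing a Laplacian solver through its expected progress is due to Kelner, Orecchia, Sidford and Zhu~\cite{KOSZ}.
The use of sampled preconditioners that need not be spectral approximations is due to Cohen, Kyng, Pachocki, Peng and Rao~\cite{CKPPR}.
Kyng and Sachdeva~\cite{KS} introduced elimination in random order with sparsified cliques.
Section~\ref{sec:elim} is a variant of their method in which all errors have the same sign.

We estimate effective resistances by random projection, following Spielman and Srivastava~\cite{SS}.
We measure them in a uniform sample, following Cohen, Lee, Musco, Musco, Peng and Sidford~\cite{CLMMPS}, and Lemma~\ref{lem:tau}(a) is their argument.
Our clusters are related to the tree decompositions of~\cite{ST} and to the rooted forests of M\k{a}dry~\cite{Madry}.
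Correcting a solution by a vector that is constant on clusters is the basic step of aggregation multigrid.
Appendix~\ref{sec:list} combines randomly shifted dyadic grids, a standard tool in geometric algorithms, with the sampling lemma of Karger, Klein and Tarjan~\cite{KKT}.

What we add is the sweep of Section~\ref{sec:sweep} with its second-order analysis, the search for important edges at all levels at once, and the recursion that joins the two reductions.

\section{Background}\label{sec:background}

The first result that we quote is Theorem 1.1 of Batson, Spielman and Srivastava~\cite{BSS}, with their parameter set to $35^2=1225$.
Note that $(36/34)^2<9/8$.

\begin{theorem}[Linear-Size Sparsifiers]\label{thm:bss}
Given a weighted simple graph $F$ on $d$ vertices, one can find in time polynomial in $d$ a weighted graph $\widetilde F$ on the same vertices, with at most $1225d$ edges, such that $L_F\pleq L_{\widetilde F}\pleq(9/8)L_F$.
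\end{theorem}

Their algorithm first puts the edge vectors in isotropic position.
This can be done with a Cholesky factorization, so the algorithm runs in our model.

In the next theorem, a graph has $N$ vertices and $M$ edges, and ties between edge lengths are broken in a fixed order.

\begin{theorem}[Spanning Forests]\label{thm:mst}\leavevmode
\begin{enumerate}
\item[(a)] {\rm\cite{KKT}} A minimum or maximum spanning forest can be found in expected time $O(N+M)$.
\item[(b)] {\rm\cite{King,Hagerup}} Given a forest and $q$ pairs of vertices, one can find the longest edge on the path joining each pair, or report that there is no path, in total time $O(N+q)$.
\item[(c)] {\rm\cite{KKT}} Sample each edge independently with probability $p$, and let $F$ be the minimum spanning forest of the sample.
In expectation, at most $N/p$ edges $e$ of the graph have ends that are disconnected in $F$ or are joined in $F$ by a path containing an edge longer than $e$.
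\end{enumerate}
\end{theorem}

If $S$ is a sum of fixed real numbers with independent uniform signs, then $\E S^4\le3(\E S^2)^2$.
The Paley--Zygmund inequality therefore gives
\begin{equation}\label{eqn:pz}
\Pr\left[S^2\ge \E S^2/4\right]\ge3/16 .
\end{equation}

To \emph{sample at rate $1/h$} is to select each edge independently with probability $1/h$.
This takes expected time $O((1+m/h)\log h)$, since the geometric gap between consecutive selected edges can be generated by doubling and binary search.

\begin{proposition}[Refinement]\label{pro:refine}
Let $Z_1,\dots,Z_t$ be independent $\delta$-solvers for $G$.
Given $r$, start from $y=0$ and set $y\leftarrow y+Z_i(r-Ly)$ for $i=1,\dots,t$.
The map from $r$ to $y$ is a $\delta^t$-solver.
It has a circuit consisting of those for the $Z_i$ and $O(tm)$ further instructions.
\end{proposition}
\begin{proof}
If $r=Lx$, then step $i$ multiplies $x-y$ by $I-Z_iL$.
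This matrix is independent of the current value of $x-y$.
\end{proof}

\section{Eliminating Vertices}\label{sec:elim}

Let $v$ be a vertex, and let $\mathrm{St}_v$ be the Laplacian of the edges at $v$.
Set $c=\mathrm{St}_v\chi_v/\sqrt{\mathrm{St}_v(v,v)}$.
One step of Cholesky factorization writes
\[
\mathrm{St}_v=cc^T+\mathrm{Cl}_v,
\]
where $\mathrm{Cl}_v$ is the Laplacian of a weighted clique on the neighbors of $v$.
We replace this clique by a sparse graph that dominates it.

\begin{algbox}
$(G',M)=\mathtt{Eliminate}(G,k)$
\begin{enumerate}
\item Set $G_n=G$ and $n'=\lceil n/k\rceil$.
\item For $i=n,n-1,\dots,n'+1$:
\begin{enumerate}
\item Let $m_i$ be the number of edges of $G_i$. Choose $v_i$ uniformly among the vertices of $G_i$ that meet at most $4m_i/i$ edges.
\item Write $\mathrm{St}_{v_i}=c_ic_i^T+\mathrm{Cl}_{v_i}$ in the graph $G_i$.
\item Form $G_{i-1}$ by deleting $v_i$ and adding the sparsifier of $\mathrm{Cl}_{v_i}$ from Theorem~\ref{thm:bss}.
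\end{enumerate}
\item Return $G'=G_{n'}$ and $M=L_{G'}+\sum_{i>n'}c_ic_i^T$, in this factored form.
\end{enumerate}
\end{algbox}

\begin{lemma}[\texttt{Eliminate}]\label{lem:elim}
Let $k\ge2$ and $K$ be constants, and suppose that $n>k$ and $m\le Kn$.
Then \texttt{Eliminate} runs in expected time $O_{k,K}(m)$, and $G'$ is connected and has at most $k^{4900}m$ edges.
Moreover, $L\pleq M$ always, and $\E M\pleq\sqrt{k}\,L$.
\end{lemma}
\begin{proof}
Each step preserves connectivity, and $m_{i-1}\le(1+4900/i)m_i$.
As $\sum_{i=n'+1}^n1/i\le\ln k$, every $m_i$ is at most $k^{4900}m$.
So $v_i$ meets at most $4Kk^{4901}$ edges, and its clique is sparsified in constant time.
At least half of the vertices are eligible in step 2(a), so rejection sampling finds $v_i$ in constant expected time.

Let $M_i=L_{G_i}+\sum_{l>i}c_lc_l^T$, so that $M_n=L$ and $M_{n'}=M$.
By Theorem~\ref{thm:bss},
\[
0\pleq M_{i-1}-M_i\pleq\mathrm{Cl}_{v_i}/8\pleq\mathrm{St}_{v_i}/8 .
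\]
This gives $L\pleq M$.
The stars of $G_i$ sum to $2L_{G_i}$, and no vertex is chosen with probability above $2/i$.
Conditioned on the earlier steps, we therefore have $\E\,\mathrm{St}_{v_i}\pleq(4/i)L_{G_i}\pleq(4/i)M_i$.
Hence $\E M\pleq\prod_{i>n'}(1+1/(2i))L\pleq\sqrt k\,L$.
\end{proof}

\begin{theorem}[Vertex Reduction]\label{thm:vertices}
Under the hypotheses of Lemma~\ref{lem:elim}, there is an algorithm \texttt{ReduceVertices} that builds a solver for $G$ with overhead $O_{k,K}(m)$.
It makes $\lceil3\sqrt k\rceil$ calls, each on a graph with $\lceil n/k\rceil$ vertices and at most $k^{4900}m$ edges.
\end{theorem}
\begin{proof}
Run \texttt{Eliminate}, and call for a solver $Z'$ for $G'$.
Given $r$, use forward substitution to write $r=r'+\sum_i\gamma_ic_i$, with $r'$ supported on the vertices of $G'$.
Use backward substitution to find the vector $\tilde y$ that equals $Z'r'$ on those vertices and satisfies $c_i^T\tilde y=\gamma_i$ for all $i$.
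This defines a linear circuit.

Let $r=Lx$.
Each $c_i$ has entries summing to zero, and so $r'$ does too.
Let $y$ be the vector that the circuit would produce with $L_{G'}^\dagger$ in place of $Z'$.
Then $My=r$.
We have $\norm{\tilde y-y}_M=\norm{\tilde y-y}_{G'}$ and $\norm{y}_{G'}\le\norm{y}_M$.
Conditioned on the output of \texttt{Eliminate}, the expectation of $\norm{\tilde y-y}_M^2$ is thus at most $\norm y_M^2/16$.
Since $L\pleq M$,
\[
\norm{x-\tilde y}_L^2\le\norm x_L^2-2y^TM\tilde y+\norm{\tilde y}_M^2
=\norm x_L^2-\norm y_M^2+\norm{\tilde y-y}_M^2 .
\]
Expanding $\|y-x/\sqrt k\|_M^2\ge0$ gives $\norm y_M^2\ge2\norm x_L^2/\sqrt k-\norm x_M^2/k$.
By Lemma~\ref{lem:elim}, it follows that $\E\norm y_M^2\ge\norm x_L^2/\sqrt k$.
Therefore
\[
\E\norm{x-\tilde y}_L^2\le\Big(1-\frac{15}{16\sqrt k}\Big)\norm x_L^2 .
\]
Now apply Proposition~\ref{pro:refine} to $\lceil3\sqrt k\rceil$ independent copies of this construction.
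The result is a solver because $e^{-45/16}<1/16$.
\end{proof}

\section{The Recursive Solver}\label{sec:solver}

The following routine answers every call made by either reduction.
The constants $k$ and $\beta$ are chosen in the proof below.

\begin{algbox}
$Z=\mathtt{BuildSolver}(G)$
\begin{enumerate}
\item If $n\le k$, return a circuit for $L^\dagger$.
\item Otherwise, if $m\ge\beta^{10}n$, return $\mathtt{ReduceEdges}(G)$.
\item Otherwise, return $\mathtt{ReduceVertices}(G)$, with $K=\beta^{10}$.
\end{enumerate}
\end{algbox}

\begin{lemma}[\texttt{BuildSolver}]\label{lem:build}
For suitable constants $k$ and $\beta$, \texttt{BuildSolver} returns a circuit for a solver for $G$ in expected time $O(m)$.
\end{lemma}
\begin{proof}
Set $\alpha=1/49000$ and $\Phi(G)=n^{1-\alpha}m^{\alpha}$, so that $1\le\Phi(G)\le2m$.
A circuit is no larger than the time taken to write it.
So there is an absolute constant $C_0\ge1$ such that a call that takes time $t$, together with the use of its result, costs at most $C_0t$.

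In step 3, the potentials of the graphs passed to calls sum to at most
\[
4\sqrt k\,(2/k)^{1-\alpha}k^{4900\alpha}\,\Phi(G)\le8k^{-1/3}\Phi(G).
\]
Choose $k$ so that $8C_0k^{-1/3}\le1/2$.

In step 2, the potentials of these graphs sum to at most $\theta\Phi(G)$ and their numbers of edges sum to at most $\theta m$, where
\[
\theta=C_1\sum_{j\ge0}h_j^{-\alpha/4}\log^2h_j .
\]
Choose an integer $\beta\ge\beta_0$ so that $C_0\theta\le1/2$ whenever $h_0\ge\beta$.

Every call now at least halves $\Phi$, so we may argue by induction on $\lfloor\log\Phi\rfloor$.
The output is a solver by Theorems~\ref{thm:edges} and~\ref{thm:vertices}.
Choose $C_2\ge2C_1$ so that step 1 takes time at most $C_2m$.
We claim that, for a suitable constant $C_3$, the expected time is at most
\[
C_3\Phi(G)+C_2m .
\]
In step 2 it is at most $(C_3\Phi(G)+C_2m)/2+C_1m$, which is small enough.
In step 3 it is at most $C_3\Phi(G)/2+C_4m$.
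Here $C_4m$ covers the overhead and the $C_2$-terms of the calls, so $C_4$ depends only on $k$, $K$, $C_0$ and $C_2$.
In this step $m\le K\Phi(G)$, so we may take $C_3=2KC_4$.
\end{proof}

\begin{theorem}[Linear-Time Solver]\label{thm:main}
There is a randomized algorithm that takes an SDD matrix $A$ with $m$ nonzero entries, a vector $b$, and $0<\epsilon\le1/2$, runs in time $O(m\log(1/\epsilon))$, and returns $\tilde x$ with
\[
\E\norm{\tilde x-A^\dagger b}_A^2\le\epsilon^2\norm{A^\dagger b}_A^2 .
\]
\end{theorem}
\begin{proof}
By Appendix~\ref{sec:gremban}, we may assume that $A$ is the Laplacian of a connected graph and that $b$ lies in its image.
Run \texttt{BuildSolver}, but stop it and use the zero matrix if it exceeds 16 times the bound of Lemma~\ref{lem:build}.
This happens with probability at most $1/16$, and the zero matrix has relative error 1.
So we obtain a $(1/\sqrt8)$-solver in worst-case time $O(m)$.
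Apply Proposition~\ref{pro:refine} to $\lceil\log(1/\epsilon)\rceil$ independent copies.
\end{proof}

By Markov's inequality, we can obtain $\norm{\tilde x-A^\dagger b}_A\le\epsilon\norm{A^\dagger b}_A$ with probability at least $1-p$ in time $O(m\log(1/(\epsilon p)))$.
It remains to prove Theorem~\ref{thm:edges}.

\section{A Hierarchy of Clusters}\label{sec:clusters}

Let $T$ be a maximum-weight spanning tree of $G$.
We will construct partitions $\cP_0,\dots,\cP_J$ of $V$ into \emph{clusters}, each of which induces a subtree of $T$.
The partition $\cP_0$ consists of singletons, and $\cP_J=\{V\}$.
Every cluster has a \emph{center} vertex.
A cluster of $\cP_{j+1}$ is a union of clusters of $\cP_j$, and it inherits the center of one of them.

Let $n_j=|\cP_j|$, and let $P_j$ be the $n$-by-$n_j$ matrix whose columns are the indicator vectors of the clusters.
Its image $W_j$ is the space of vectors that are constant on each cluster.
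For a graph $F$ on $V$, we write $F/\cP_j$ for the result of contracting every cluster.
Its Laplacian is $P_j^TL_FP_j$.
Let $Q_jy\in W_j$ be the vector whose value on each cluster is the value of $y$ at the center.
Note that $Q_{j+1}Q_j=Q_{j+1}$.

\begin{lemma}[Clusters]\label{lem:clusters}
In expected time $O(m)$, one can construct $T$ and such a hierarchy so that, for every $j<J$,
\begin{enumerate}
\item[(a)] $2\le n_j\le m/h_j^{10}$;
\item[(b)] $\norm{z-Q_{j+1}z}_L\le5h_j^6\norm z_T$ for all $z\in W_j$;
\item[(c)] $\norm{Q_jy}_L\le h_j^{147}\norm y_L$ for all $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds for $j=0$ by~\eqref{eqn:h}.
Suppose that we have $\cP_j$ and that it satisfies (a).
Write $h=h_j$ and $T_j=T/\cP_j$.
Define the mass of a cluster to be $h^{10}$ plus the number of edge ends of $G$ that lie in it.
The total mass is at most $3m$.

Root $T_j$ and pass mass from the leaves toward the root.
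When the mass accumulated at a cluster reaches $3h^{11}$, mark that cluster and pass nothing to its parent.
If nothing gets marked, mark the root.
At most $\max(1,m/h^{11})$ clusters are marked.
Deleting them from $T_j$ leaves components of mass less than $3h^{11}$.

Identify the marked clusters to a single node $\star$, and let $F$ be a maximum-weight spanning tree of the multigraph into which this turns $T_j$.
When we undo the identification, $F$ becomes a forest with one marked cluster in each tree.
Merge each tree into a cluster of $\cP_{j+1}$, which takes the center of its marked cluster.
If $n_{j+1}=1$, set $J=j+1$.
Otherwise $n_{j+1}\le m/h^{11}\le m/h_{j+1}^{10}$, as (a) requires.
The level takes expected time $O(n_j)$, and $\sum_jn_j=O(m)$.

To prove (b), let $\pi_e$ be the path in $F$ between the nodes containing the ends of an edge $e\in E$.
Each component of $F-\star$ has mass less than $3h^{11}$.
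So it has fewer than $3h$ nodes and contains fewer than $3h^{11}$ edge ends.
Thus each path $\pi_e$ has at most $6h$ edges, and each edge of $F$ lies on at most $3h^{11}$ of these paths.

Every edge of $\pi_e$ has weight at least $w_e$.
Indeed, the ends of $e$ are connected in $T$ by edges of weight at least $w_e$.
This property survives contraction, identification, and passing to a maximum-weight spanning tree.

The vector $d=z-Q_{j+1}z$ vanishes on the marked clusters, so it defines a function on the nodes of $F$.
It satisfies $a_f^Td=a_f^Tz$ for every $f\in F$.
By the Cauchy--Schwarz inequality,
\[
\norm d_L^2=\sum_e(a_e^Td)^2\le6h\sum_e\sum_{f\in\pi_e}(a_f^Tz)^2\le18h^{12}\norm z_T^2 .
\]

For (c), apply (b) to $z=Q_ly$.
This gives $\norm{Q_{l+1}y}_L\le(1+5h_l^6)\norm{Q_ly}_L\le h_l^7\norm{Q_ly}_L$.
Multiply these inequalities and use~\eqref{eqn:growth}.
\end{proof}

We store a vector in $W_j$ as a list of $n_j$ numbers.
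The cluster of $\cP_j$ containing a given vertex can be found in time $O(j+1)$ by following pointers.

\section{Finding the Important Edges}\label{sec:probes}

\subsection{Base Graphs}

Let $U_0$ be a sample of $E$ at rate $1/h_0$.
Form $U_{j+1}$ by keeping each edge of $U_j$ with probability $h_j/h_{j+1}$.
Then $U_j$ is a sample at rate $1/h_j$.
The \emph{base graphs} are $X_j=T\cup U_j$ for $j<J$, and $X_J=T$, all with the weights of $G$.

For a vector $\zeta$ whose entries sum to zero, define
\[
\norm{\zeta}_{j*}^2=\zeta^TP_j\big(P_j^TL_{X_j}P_j\big)^\dagger P_j^T\zeta
=\max\big\{(\zeta^Tz)^2: z\in W_j,\ \norm z_{X_j}\le1\big\}.
\]
The \emph{leverage} of an edge $e$ at level $j$ is $\tau_j(e)=\norm{a_e}_{j*}^2$.
It is $w_e$ times the effective resistance between the ends of $e$ in $X_j/\cP_j$.
In particular, $\tau_J(e)=0$.

\begin{lemma}[Leverage]\label{lem:tau}
For every $j<J$,
\begin{enumerate}
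\item[(a)] $\E\sum_e\min(1,\tau_j(e))\le3m/h_j^9$;
\item[(b)] $1+\sqrt{\tau_j(e)}\le h_j^7\big(1+\sqrt{\tau_{j+1}(e)}\big)$ for every edge $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
The leverages of the edges of $X_j$ sum to $n_j-1$.
So the edges of $T$ contribute at most $n_j$ to the sum in (a).
For $e\notin T$, let $t_e$ be the leverage that $e$ would have if $X_j$ were replaced by $X_j\setminus\{e\}$.
The event $e\in U_j$ has probability $1/h_j$ and is independent of $t_e$.
When it occurs, $\tau_j(e)=t_e/(1+t_e)$.
Hence
\[
\sum_{e\notin T}\E\,\frac{t_e}{1+t_e}\le h_jn_j .
\]
In every case $\min(1,\tau_j(e))\le\min(1,t_e)\le2t_e/(1+t_e)$.
The expectation in (a) is therefore at most $3h_jn_j\le3m/h_j^9$.

For (b), take $z\in W_j$ with $\norm z_{X_j}\le1$, and put $s=5h_j^6$.
Lemma~\ref{lem:clusters}(b) gives $\norm{z-Q_{j+1}z}_L\le s$.
As $X_{j+1}\subseteq X_j$, we also have $\norm{Q_{j+1}z}_{X_{j+1}}\le1+s$.
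Thus $|a_e^Tz|\le s+(1+s)\sqrt{\tau_{j+1}(e)}$, and (b) follows.
\end{proof}

\subsection{Probes}

To draw a \emph{probe of level $i$}, we call for a solver $Z$ for $X_i/\cP_i$, choose independent uniform signs $g_f$, and set
\[
Y=4h_i^4\,P_iZ^TP_i^T\sum_{f\in X_i}g_fa_f\ \in W_i .
\]
Edges inside a cluster of $\cP_i$ contribute nothing and can be skipped.
We say that $Y$ \emph{catches} an edge $e$ if $|a_e^TY|>1$.

\begin{lemma}[Probes]\label{lem:probe}
Fix the base graphs, and let $Y$ be a probe of level $i$.
For every edge $e$, we have $\E(a_e^TY)^2\le25h_i^8\tau_i(e)$.
If $\tau_i(e)>h_i^{-8}$, then $Y$ catches $e$ with probability at least $1/8$.
\end{lemma}
\begin{proof}
Let $z=P_iZP_i^Ta_e$.
Then $a_e^TY=4h_i^4\sum_fg_f\,a_f^Tz$.
Conditioned on $Z$, the second moment of this sum is $16h_i^8\norm z_{X_i}^2$.

Let $z^*$ be the vector obtained in place of $z$ when $Z$ is the pseudo-inverse.
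Then $\norm{z^*}_{X_i}^2=\tau_i(e)$ and $\E\norm{z-z^*}_{X_i}^2\le\tau_i(e)/16$.
So $\E\norm z_{X_i}^2\le(5/4)^2\tau_i(e)$, which is the first claim.

By Markov's inequality, $\norm z_{X_i}^2\ge\tau_i(e)/4$ with probability at least $3/4$.
If this happens and $\tau_i(e)>h_i^{-8}$, the conditional second moment exceeds 4.
By~\eqref{eqn:pz}, the probability that $Y$ catches $e$ is at least $(3/4)(3/16)>1/8$.
\end{proof}

For every pair $0\le j\le i<J$, we draw $q_i=5000\lceil\log h_i\rceil$ probes of level $i$ and \emph{assign} them to $j$.
All of these probes are drawn independently.
Let $S_j$ be the set of edges caught by some probe assigned to $j$.
No probe is assigned twice, so the sets $S_j$ are independent once the base graphs are fixed.

The probes of levels above $j$ are there to handle edges of very large leverage.
Such an edge is still important at a coarse level, where we can afford many probes.

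\begin{lemma}[Missed Edges]\label{lem:missed}
Fix the base graphs.
For every $j<J$ and every edge $e$,
\[
\tau_j(e)^2\Pr[e\notin S_j]\le h_j^{-16}.
\]
\end{lemma}
\begin{proof}
We may assume that $\tau_j(e)>h_j^{-8}$.
Let $i$ be the largest index with $\tau_i(e)>h_i^{-8}$, so that $j\le i<J$ and $\tau_{i+1}(e)\le1$.
By Lemma~\ref{lem:tau}(b) and~\eqref{eqn:growth}, we have $\sqrt{\tau_j(e)}\le2h_i^{147}\le h_i^{148}$.
By Lemma~\ref{lem:probe}, $\Pr[e\notin S_j]\le(7/8)^{q_i}\le h_i^{-625}$.
The product in the statement is thus at most $h_i^{592-625}\le h_j^{-16}$.
\end{proof}

Let $\cY_i$ be the set of all probes of level $i$.
Its size is $d_i=(i+1)q_i=O(\log^2h_i)$.
Define
\[
N_i=\sum_{e\in E}\min\Big(1,\sum_{Y\in\cY_i}|a_e^TY|\Big).
\]
Lemma~\ref{lem:probe}, the Cauchy--Schwarz inequality and Lemma~\ref{lem:tau}(a) give
\begin{equation}\label{eqn:N}
\E N_i\le5d_ih_i^4\,\E\sum_e\sqrt{\min(1,\tau_i(e))}
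\le5d_ih_i^4\sqrt{m\cdot3m/h_i^9}\le9d_im/\sqrt{h_i}.
\end{equation}
As $|S_j|\le\sum_{i\ge j}N_i$, it follows that
\begin{equation}\label{eqn:S}
\E|S_j|=O\big(m\log^2h_j/\sqrt{h_j}\big).
\end{equation}

We do not have time to test every edge against every probe.
The next lemma, proved in Appendix~\ref{sec:list}, avoids doing so.
It is important that it makes no errors, since errors could correlate the sets $S_j$.

\begin{lemma}[\texttt{ListCaught}]\label{lem:list}
Given the hierarchy and the probes, \texttt{ListCaught} outputs exactly the pairs $(e,Y)$ for which $Y$ catches $e$.
Its expected time is $O\big(m+\sum_jd_j\sum_{i\ge j}N_i\big)$.
\end{lemma}

By~\eqref{eqn:N}, this time has expectation $O(m)$.

\section{Sweeping Through the Levels}\label{sec:sweep}

\subsection{One Level}

Call an edge \emph{free} at level $j$ if it is not in $X_j\cup S_j$.
The graph $H_j$ contains the edges of $X_j\cup S_j$ with their original weights.
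It also contains a fresh sample of the free edges at rate $1/h_j$, with their weights multiplied by $h_j$.
Let $\Lhat_j$ be its Laplacian.
Then
\[
L_T\pleq L_{X_j}\pleq\Lhat_j,\qquad\text{and}\qquad\E[\Lhat_j\mid X_j,S_j]=L .
\]

The next lemma describes the error caused by solving on $W_j$ with $\Lhat_j$ in place of $L$.
The first-order part of this error is small in the norm of $L$.
We control the remainder only in the norm of $T$.
However, the remainder is so small that it can absorb the factor $5h_j^6$ in Lemma~\ref{lem:clusters}(b).

\begin{lemma}[Sampling Error]\label{lem:level}
Fix the base graphs, a level $j<J$, and a vector $y$.
Write $h=h_j$, $\Lhat=\Lhat_j$ and $\Delta=\Lhat-L$.
Let $u\in W_j$ satisfy
\[
z^T\Lhat u=-z^T\Delta y\qquad\text{for all }z\in W_j .
\]
Then $u=u_1+u_2$, where $u_1,u_2\in W_j$ and
\[
\E\norm u_{\Lhat}^2\le h^{-7}\norm y_L^2,\qquad
\E\norm{u_1}_L^2\le h^{-7}\norm y_L^2,\qquad
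\E\norm{u_2}_T^2\le16h^{-14}\norm y_L^2 .
\]
The expectations are over both $S_j$ and the sample.
\end{lemma}
\begin{proof}
Let $\phi_e=a_e^Ty$, and scale $y$ so that $\sum_e\phi_e^2=1$.
For a free edge $e$, let $\xi_e$ be 1 if $e$ is sampled and 0 otherwise, and let $\eta_e=h\xi_e-1$.
Then $\Delta=\sum_{e\text{ free}}\eta_ea_ea_e^T$.
Given $S_j$, the $\eta_e$ are independent, with mean zero and variance at most $h$.

Set $s_e=h\tau_j(e)$ if $e$ is free, and $s_e=0$ otherwise.
Lemma~\ref{lem:missed} gives $\E s_e^2\le h^{-14}$.
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn:s}
\E s_e\le h^{-7}\qquad\text{and}\qquad\E s_es_f\le h^{-14}\qquad\text{for all }e,f.
\end{equation}

Let $\Theta=P_j(P_j^TLP_j)^\dagger P_j^T$ and $\Pi_{ef}=a_e^T\Theta a_f$.
These do not depend on $S_j$ or on the sample.
From $\Theta L\Theta=\Theta$ and $L_{X_j}\pleq L$, we obtain
\begin{equation}\label{eqn:Pi}
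\sum_{e\in E}\Pi_{ef}^2=\Pi_{ff}\le\min(1,\tau_j(f)).
\end{equation}

Set $u_1=-\Theta\Delta y$, so that $z^TLu_1=-z^T\Delta y$ for all $z\in W_j$.
Both $L$ and $\Lhat$ dominate $L_{X_j}$.
So both $\norm{u_1}_L$ and $\norm u_{\Lhat}$ are at most $\norm{\Delta y}_{j*}$.
The first two bounds now follow from
\[
\E\norm{\Delta y}_{j*}^2\le\sum_e\phi_e^2\,\E s_e\le h^{-7}.
\]

Set $u_2=u-u_1$.
For all $z\in W_j$,
\[
z^T\Lhat u_2=z^T(L-\Lhat)u_1=z^T\Delta\Theta\Delta y .
\]
Using the identity $\eta_e^2=(h-1)h\xi_e-\eta_e$, we write $\Delta\Theta\Delta y=\zeta_1+\zeta_2-\zeta_3$, where
\[
\zeta_1=\sum_{e\ne f}\eta_e\eta_f\Pi_{ef}\phi_fa_e,\qquad
\zeta_2=\sum_e(h-1)h\xi_e\Pi_{ee}\phi_ea_e,\qquad
\zeta_3=\sum_e\eta_e\Pi_{ee}\phi_ea_e .
\]
These sums run over free edges.
A sampled edge has weight $hw_e$ in $H_j$, so the Cauchy--Schwarz inequality gives
\[
|u_2^T\zeta_2|\le\gamma\norm{u_2}_{\Lhat},\qquad\text{where}\qquad
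\gamma^2=\sum_{e\text{ free}}h\xi_e(h-1)^2\Pi_{ee}^2\phi_e^2 .
\]
Taking $z=u_2$ above, we find
\begin{equation}\label{eqn:u2}
\norm{u_2}_T\le\norm{u_2}_{\Lhat}\le\norm{\zeta_1}_{j*}+\gamma+\norm{\zeta_3}_{j*}.
\end{equation}

By~\eqref{eqn:Pi}, each of $\E\gamma^2$ and $\E\norm{\zeta_3}_{j*}^2$ is at most $\sum_e\phi_e^2\,\E s_e^2\le h^{-14}$.
To bound $\zeta_1$, note that the products $\eta_e\eta_f$ for distinct unordered pairs are uncorrelated given $S_j$.
The coefficient of $\eta_e\eta_f$ is $\Pi_{ef}(\phi_fa_e+\phi_ea_f)$.
Hence
\[
\E\big[\norm{\zeta_1}_{j*}^2\,\big|\,S_j\big]
\le2\sum_{e\ne f\text{ free}}h^2\,\Pi_{ef}^2\,\phi_f^2\,\tau_j(e)
\le2\sum_{f:\,\Pi_{ff}>0}\phi_f^2\sum_e\frac{\Pi_{ef}^2}{\Pi_{ff}}\,s_es_f ,
\]
where the last step uses $\Pi_{ff}\le\tau_j(f)$.
By~\eqref{eqn:s} and~\eqref{eqn:Pi}, $\E\norm{\zeta_1}_{j*}^2\le2h^{-14}$.
The root mean square of the right side of~\eqref{eqn:u2} is therefore at most $(2+\sqrt2)h^{-7}\le4h^{-7}$.
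\end{proof}

\subsection{The Sweep}

For each $j<J$, we make $80\lceil\log h_j\rceil$ calls on $H_j/\cP_j$.
Proposition~\ref{pro:refine} combines their results into an $h_j^{-160}$-solver $Z_j$ for that graph.
We then define the following linear map.

\begin{algbox}
$y=\mathtt{Sweep}(r)$
\begin{enumerate}
\item Set $y^0=0$.
\item For $j=0,\dots,J-1$:
\begin{enumerate}
\item Set $z_j=P_jZ_jP_j^T(r-\Lhat_jy^j)$.
\item Set $y^{j+1}=y^j+z_j-Q_{j+1}z_j$.
\end{enumerate}
\item Return $y^J$.
\end{enumerate}
\end{algbox}

\begin{lemma}[Correctness of \texttt{Sweep}]\label{lem:sweep}
\texttt{Sweep} is a $(1/8)$-solver for $G$.
\end{lemma}
\begin{proof}
Fix the base graphs, and let $r=Lx$ with $\norm x_L=1$.
We track the error that no correction from $W_j$ can remove:
\[
\varepsilon_j=\min_{z\in W_j}\norm{y^j+z-x}_L .
\]
We have $\varepsilon_0=0$ and $\varepsilon_J=\norm{y^J-x}_L$.

The triples $(S_j,H_j,Z_j)$ are independent of one another, and $y^j$ depends only on those of earlier levels.
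Condition on the earlier levels, and write $h=h_j$.
Let $y\in y^j+W_j$ attain the minimum $\varepsilon_j$.
Then
\[
\norm y_L\le1+\varepsilon_j,\qquad\text{and}\qquad z^TLy=z^Tr\quad\text{for all }z\in W_j .
\]
By induction $Q_jy^j=0$, and so $y=y^j+Q_jy$.

Let $u=u_1+u_2$ be as in Lemma~\ref{lem:level} for this $y$, and put $\hat z=Q_jy+u$.
For $z\in W_j$,
\[
z^T\Lhat_j(y^j+\hat z)=z^T\Lhat_jy-z^T\Delta y=z^Tr .
\]
Thus $\hat z$ is an exact solution of the system that step 2(a) solves approximately.
Write $z_j=\hat z+u_3$.
Conditioned on $H_j$, the mean square of $\norm{u_3}_{\Lhat_j}$ is at most $h^{-320}\norm{\hat z}_{\Lhat_j}^2$.

Since $\E\Lhat_j=L$, Lemmas~\ref{lem:clusters}(c) and~\ref{lem:level} show that the root mean square of $\norm{\hat z}_{\Lhat_j}$ is at most $(h^{147}+1)\norm y_L$.
It follows that
\[
\E\norm{u_3}_T^2\le h^{-14}\norm y_L^2 .
\]

The vector $y^{j+1}$ differs from $y+u_1+u_2+u_3$ by an element of $W_{j+1}$.
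Applying Lemma~\ref{lem:clusters}(b) to $u_2$ and $u_3$, we obtain
\[
\varepsilon_{j+1}\le\varepsilon_j+\norm{u_1}_L+5h^6\big(\norm{u_2}_T+\norm{u_3}_T\big).
\]
The terms added to $\varepsilon_j$ have conditional root mean square at most
\[
\big(h^{-7/2}+25h^{-1}\big)\norm y_L\le26(1+\varepsilon_j)/h .
\]
Now remove the conditioning on earlier levels, and let $\mathcal E_j=(\E\varepsilon_j^2)^{1/2}$.
By Minkowski's inequality, $1+\mathcal E_{j+1}\le(1+26/h_j)(1+\mathcal E_j)$.
Hence $\mathcal E_J\le e^{52/h_0}-1\le1/8$.
\end{proof}

\subsection{The Edge Reduction}

\begin{algbox}
$Z=\mathtt{ReduceEdges}(G)$
\begin{enumerate}
\item Construct $T$ and the hierarchy of Lemma~\ref{lem:clusters}.
\item Draw the base graphs and the probes. Use \texttt{ListCaught} to find the sets $S_j$.
\item For each $j<J$, draw $H_j$ and build $Z_j$.
\item Return a circuit for \texttt{Sweep}.
\end{enumerate}
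If a call on $X_j/\cP_j$ or $H_j/\cP_j$ would involve more than $m/h_j^{1/4}$ edges, stop and return the zero matrix instead.
\end{algbox}

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
Level $j$ makes $d_j+80\lceil\log h_j\rceil=O(\log^2h_j)$ calls.
Their graphs are connected because they contain $T/\cP_j$.
They have $n_j\le n$ vertices, and the stopping rule bounds their numbers of edges.

For the analysis, consider an idealized run that never stops, and in which any oversized call is answered by the exact pseudo-inverse.
All the preceding lemmas apply to this run.
The real run agrees with it unless the real run stops.

The graph $X_j/\cP_j$ is a subgraph of $H_j/\cP_j$.
By~\eqref{eqn:S}, the expected number of edges of $H_j/\cP_j$ is at most
\begin{equation}\label{eqn:size}
n_j+2m/h_j+\E|S_j|=O\big(m\log^2h_j/\sqrt{h_j}\big).
\end{equation}
By Markov's inequality, the real run stops with probability $O(\sum_jh_j^{-1/4}\log^2h_j)$.
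This is at most $1/32$ if $\beta_0$ is large enough.
By Lemma~\ref{lem:sweep}, the mean-square relative error is then at most $1/64+1/32<1/16$.
So the output is a solver.

It remains to bound the overhead, and it suffices to do so for the idealized run.
Step 1 and \texttt{ListCaught} take expected time $O(m)$.
At level $j$ we only handle the edges of $T/\cP_j$, $U_j$, $S_j$ and the fresh sample, whose expected number is bounded by~\eqref{eqn:size}.
Sampling them, locating their ends, forming the probes and assembling $Z_j$ take $O(\log^2h_j)$ time per edge.

The circuit for \texttt{Sweep} does not form the intermediate vectors $y^j$ in full.
It computes all the vectors $P_j^Tr$ in one pass up the hierarchy.
It stores each $z_l-Q_{l+1}z_l$ as $n_l$ numbers.
To compute $P_j^T\Lhat_jy^j$, it needs $y^j$ only at the ends of the edges of $H_j/\cP_j$, and each such value is a sum of $j$ stored numbers.
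Finally, it computes $y^J$ in one pass down the hierarchy.
The two passes use $O(\sum_jn_j)$ instructions.
The total overhead is
\[
O(m)+\sum_jO\big(m\log^4h_j/\sqrt{h_j}\big)=O(m).\qedhere
\]
\end{proof}

\appendix

\section{Reduction to Laplacians}\label{sec:gremban}

We use a form of the reduction of Gremban~\cite{Gremban}.
Create two vertices $i^+$ and $i^-$ for each row $i$ of $A$.
For $i<j$ with $A(i,j)<0$, add the edges $(i^+,j^+)$ and $(i^-,j^-)$.
For $i<j$ with $A(i,j)>0$, add the edges $(i^+,j^-)$ and $(i^-,j^+)$.
Give all of these edges weight $|A(i,j)|$.
If $A(i,i)-\sum_{j\ne i}|A(i,j)|$ is positive, add an edge $(i^+,i^-)$ whose weight is half of this excess.

The resulting graph has $O(m)$ edges.
Its Laplacian $L$ maps $(x,-x)$ to $(Ax,-Ax)$, and it commutes with the exchange of the two copies.
Hence $L^\dagger(b,-b)=(x,-x)$, where $x=A^\dagger b$.
Vectors of the form $(z,z)$ are orthogonal to those of the form $(z',-z')$ in the inner product defined by $L$.
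So, for any $(y_1,y_2)$, the vector $\tilde x=(y_1-y_2)/2$ satisfies
\[
2\norm{\tilde x-x}_A^2\le\norm{(y_1,y_2)-(x,-x)}_L^2,
\qquad\text{while}\qquad
2\norm x_A^2=\norm{(x,-x)}_L^2 .
\]
It therefore suffices to solve the system in $L$.
We treat each connected component separately, after subtracting from the right-hand side its mean on that component.
The subtraction does not change $L^\dagger(b,-b)$.

\section{Listing the Caught Edges}\label{sec:list}

Let $\sigma_e=w_e^{-1/2}$.
A probe $Y$ catches $e=(u,v)$ exactly when $|Y(u)-Y(v)|>\sigma_e$.
We will bound these differences, for all probes at once, by a quantity that one path query evaluates.

By an \emph{ultrametric} we mean a symmetric function $\rho$, with values in $[0,\infty]$, such that $\rho(u,u)=0$ and $\rho(u,v)\le\max(\rho(u,t),\rho(t,v))$ for all $u,v,t$.
The maximum of two ultrametrics is an ultrametric.
For an edge $e=(u,v)$, we write $\rho(e)$ for $\rho(u,v)$.

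For reals $s\ne t$, let $\gap(s,t)$ be the length of the shortest dyadic interval $[p2^\ell,(p+1)2^\ell)$ containing both, where $p$ and $\ell$ are integers.
Let it be $\infty$ if there is no such interval, and let $\gap(s,s)=0$.
Our model computes this function in constant time.
It is an ultrametric, and $\gap(s,t)\ge|s-t|$.

Let $\Omega\ge\max_e\sigma_e$ be a power of two, and draw $\omega$ uniformly from $[0,\Omega)$.
For $0<\sigma\le\Omega$, consider the dyadic grid whose spacing lies in $(\sigma/2,\sigma]$.
The shift $\omega$ is uniform modulo this spacing, and so
\begin{equation}\label{eqn:shift}
\Pr\big[\gap(s+\omega,t+\omega)>\sigma\big]\le2|s-t|/\sigma .
\end{equation}
Define the ultrametric
\[
\rho_j(u,v)=\max_{Y\in\cY_j}\gap\big(Y(u)+\omega,\,Y(v)+\omega\big).
\]
It depends only on the clusters of $\cP_j$ that contain $u$ and $v$.

\begin{algbox}
$\mathtt{ListCaught}$
\begin{enumerate}
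\item Set $\bar\rho_J=0$. For $j=J-1,\dots,0$:
\begin{enumerate}
\item Draw a fresh sample $R_j$ of $E$ at rate $1/h_j$.
\item Let $\lambda_j=\max(\rho_j,\bar\rho_{j+1})$. Evaluate it on the edges of $R_j$.
\item Compute a minimum spanning forest $F_j$ of $R_j/\cP_j$ under the lengths $\lambda_j$.
\item Define $\bar\rho_j(u,v)$ to be the greatest length on the path in $F_j$ between the clusters of $u$ and $v$. It is $0$ if the clusters coincide, and $\infty$ if there is no path.
\end{enumerate}
\item Set $D_{-1}=E$. For $j=0,\dots,J-1$:
\begin{enumerate}
\item Compute $D_j=\{e\in D_{j-1}:\bar\rho_j(e)>\sigma_e\}$.
\item Test every edge of $D_j$ against every probe in $\cY_j$, and output the catches.
\end{enumerate}
\end{enumerate}
\end{algbox}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
Each $\bar\rho_j$ is an ultrametric that depends only on the clusters of $\cP_j$, and hence so is each $\lambda_j$.
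Applying the ultrametric inequality for $\lambda_j$ along a path of $F_j$ gives
\[
\bar\rho_j\ge\lambda_j=\max(\rho_j,\bar\rho_{j+1}).
\]
It follows that $D_j=\{e\in E:\bar\rho_j(e)>\sigma_e\}$.
If a probe in $\cY_j$ catches $e$, then $\rho_j(e)>\sigma_e$, and so $e\in D_j$.
The output is therefore always correct.

We next bound the size of $D_j$.
Let $D_J=\emptyset$.
If $e\in D_j$, then at least one of the following holds:
\[
\bar\rho_j(e)>\lambda_j(e),\qquad\rho_j(e)>\sigma_e,\qquad e\in D_{j+1}.
\]
The lengths $\lambda_j$ are independent of $R_j$.
So, by Theorem~\ref{thm:mst}(c), the expected number of edges of the first kind is at most $h_jn_j\le m/h_j^9$.
By~\eqref{eqn:shift} and a union bound over $\cY_j$, the expected number of the second kind is at most $2N_j$.
Hence
\[
\E|D_j|\le\sum_{i\ge j}\big(m/h_i^9+2N_i\big).
\]

We evaluate $\bar\rho_{j+1}$ on $R_j$, and $\bar\rho_j$ on $D_{j-1}$, by batches of path queries using Theorem~\ref{thm:mst}(b).
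The batch for $D_{-1}=E$ takes time $O(m)$.
Locating the ends of an edge, evaluating $\rho_j$ on it, and testing it against $\cY_j$ each take time $O(d_j)$.
The remaining work therefore takes expected time
\[
\sum_jO\Big(d_j\big(n_j+m/h_j+\E|D_j|\big)\Big)
=O\Big(m+\sum_jd_j\sum_{i\ge j}N_i\Big).\qedhere
\]
\end{proof}

\end{document}
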